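\documentclass[12pt]{amsart}
\usepackage{times,amssymb}

\newcommand{\Q}{\mathbb{Q}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Ga}{\mathbb{G}_a}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\Qb}{\bar{\mathbb{Q}}}
\newcommand{\sB}{\mathcal{B}}
\newcommand{\sG}{\mathcal{G}}
\newcommand{\sL}{\mathcal{L}}
\newcommand{\sO}{\mathcal{O}}
\newcommand{\Lie}{\operatorname{Lie}}
\newcommand{\End}{\operatorname{End}}
\newcommand{\ord}{\operatorname{ord}}

\swapnumbers
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{exs}[thm]{Examples}
\newtheorem{qn}[thm]{Question}
\newtheorem{rem}[thm]{Remark}
\newtheorem{rems}[thm]{Remarks}
\numberwithin{equation}{section}

\begin{document}

\title[Density of a crystalline Frobenius]{On the density of a crystalline Frobenius and Fontaine's question on $p$-adic periods}
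\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{$p$-adic periods, crystalline Frobenius, Mumford--Tate group, Ogus conjecture}
\subjclass{11G, 11J, 14F}

\begin{abstract}
Fontaine asked whether a class which is rational on both sides of the $p$-adic period isomorphism is algebraic. That isomorphism depends on an embedding of $\Qb$ in $\Qb_p$. Y.~Andr\'e showed that the Tate conjecture gives a positive answer for sufficiently general embeddings.

We remove the restriction on the embedding for abelian varieties, at every place where the Frobenius torus has the rank of the Mumford--Tate group. Behind this lies a transcendence theorem: the crystalline Frobenius at \emph{one} such place generates the Mumford--Tate group over $\Qb$. In particular, the conjecture of Ogus holds with a single prime in place of almost all primes.

We also show that the four $p$-adic periods of a non-CM elliptic curve with good ordinary reduction are algebraically independent, for every embedding.
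\end{abstract}
\maketitle

\section*{Introduction}

Let $K$ be a number field, $\Qb$ its algebraic closure in $\C$, and $X$ a smooth projective $K$-variety. An embedding $\iota:\Qb\to\Qb_p$ induces a place $v$ of $K$ and, through the comparison theorems, an isomorphism
$$\varpi_\iota:\ H^\ast_{dR}(X)(j)\otimes_K B_{dR}\ \cong\ H^\ast_B(X)(j)\otimes_\Q B_{dR}.$$
Its matrix coefficients are the \emph{$\iota$-periods} of $X$. A class $\xi\in H^{2j}_{dR}(X_{\Qb})(j)$ is a \emph{$p$-adic de Rham--Betti class} if $\varpi_\iota(\xi)\in H^{2j}_B(X)(j)$. These classes form a graded $\Q$-space $\sG^\ast_\iota(X)$.

\begin{qn}[Fontaine]\label{Q} \

Weak form: is $\sG^\ast_\iota(X)$ spanned by algebraic classes?

Strong form: is the transcendence degree of the $\iota$-periods equal to the dimension of the motivic Galois group of $X$?
\end{qn}

Andr\'e \cite{A90} found that the answer to the strong form depends on $\iota$, already for the curve $X_0(11)$ at $p=11$. In \cite[\S 3]{A23} he proved that both forms hold if the Tate conjecture is true for the powers of $X$ and $\iota$ lies outside a meagre set. His proof moves $\iota$ by the global Galois group and applies Baire's theorem. It says nothing about a prescribed embedding.

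\medskip
We treat \emph{all} embeddings above a given place, for an abelian variety $A/K$. Call a place $v$ of good reduction \emph{of maximal rank} if the multiplicative group generated by the Frobenius eigenvalues at $v$ has the same rank as the Mumford--Tate group $G$ of $A$. View $G$ as a $\Qb$-group acting on de Rham cohomology. Our main result is the following (Theorem \ref{main}):

\smallskip
{\it If $v$ has maximal rank, no proper subgroup of $G$ defined over $\Qb$ contains a positive power of the crystalline Frobenius at $v$.}

\smallskip
We deduce (Corollary \ref{ogus} and Theorem \ref{weak}):

\smallskip
{\it A de Rham class on $A^n_{\Qb}$ which is fixed by the Frobenius at one place of maximal rank is a linear combination of Hodge classes.}

\smallskip
{\it For every $\iota$ above such a place and every $n$, the space $\sG^\ast_\iota(A^n)$ is the space of Hodge classes.}

\smallskip
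If $A$ satisfies the Mumford--Tate conjecture, the places of maximal rank have density one after a finite extension of $K$. A proof of that conjecture for all abelian varieties has been announced in \cite{OAI}; none of our proofs uses it. Granting it, the weak form of Question \ref{Q} for the powers of any abelian variety, and for all embeddings above a set of places of density one, is equivalent to the Hodge conjecture for these powers. For divisor classes we get a positive answer without any conjecture (Proposition \ref{div} and Theorem \ref{weak}). For elliptic curves we also settle the strong form, for all embeddings above an ordinary place (Theorem \ref{strong}).

\medskip
Ogus \cite{O} predicted that a de Rham class fixed by \emph{almost all} crystalline Frobenius maps is a Hodge class. For endomorphisms of abelian varieties this follows from Bost's algebraization theorem \cite{Bo}, \cite[7.4]{A04}. Tang \cite{T} proved it in all degrees for several families, among them the abelian varieties over $\Q$ with connected $\ell$-adic monodromy which satisfy the Mumford--Tate conjecture. Her combination of Serre's Frobenius tori with a statement about $H^1$ is the model for our \S 2. Those results rest on $p$-curvatures at a set of primes of density one. With one prime a different input is needed. It is a crystalline counterpart of W\"ustholz's theorem \cite{W}, which we prove in \S 1.

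We do not treat arbitrary varieties, nor places of small rank, nor the strong form in dimension $>1$.

\section{A transcendence criterion}

\subsection{Statement.} Let $K_v$ be the completion of $K$ at a finite place $v$, $k$ the residue field, and $\lambda\in K$ a uniformizer at $v$. Let $B/K$ be an abelian variety with good reduction, and $\sB$ its abelian scheme model over the local ring of $v$ in $K$.

For a smooth closed subvariety $Y\subset\sB_k$, the \emph{tube} $]Y[$ is the open subspace of $B^{an}_{K_v}$ of points which reduce into $Y$. Its de Rham cohomology is the rigid cohomology $H^\ast_{rig}(Y/K_v)$, which is functorial in $Y$ and agrees with crystalline cohomology tensored with $K_v$ \cite{Be}. In particular $H^1_{rig}(\sB_k/K_v)=H^1_{dR}(B)\otimes K_v$. We say that $\eta\in H^1_{dR}(B)$ \emph{vanishes on $Y$} if its image in $H^1_{rig}(Y/K_v)$ is zero.

\begin{thm}\label{trans}
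Suppose that $\eta\in H^1_{dR}(B/K)$ vanishes on an abelian subvariety $Y\subset \sB_k$. Then $\eta$ vanishes on an abelian subvariety of $B$ whose reduction contains $Y$.
\end{thm}

The hypothesis means that $\int\eta$ is single-valued on $]Y[$. Since $Y$ is proper with trivial normal bundle, line bundles have few sections on the thickenings of $Y$, and this forces a polynomial in $\int\eta$ to be very small. Counting sections near a compact subvariety in this way goes back to Andreotti and Hartshorne \cite{An, H}; its analogy with transcendence proofs is developed in \cite{Bo}.

We put $N=\dim B$, $g=\dim Y$ and $c=N-g$. The letter $C$ stands for positive constants which do not depend on the parameters $\delta, n, T$ below.

\subsection{Sections on the tube.} Let $I\subset\sO_\sB$ be the ideal of $Y$; it contains $\lambda$. Let $Y_n$ be the subscheme defined by $I^n$, and let $\sL$ be a line bundle on $\sB$.

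\begin{lemma}\label{count}
For $n,\delta\geq 1$, one has $\ \log\# H^0(Y_n,\sL^{\delta})\leq C\,n^{c+1}\delta^{g}$.
\end{lemma}

\begin{proof}
Both $Y$ and $\sB$ are regular, so $I^j/I^{j+1}=\operatorname{Sym}^j(I/I^2)$. The bundle $I/I^2$ is an extension of the conormal bundle of $Y$ in $\sB_k$, which is trivial of rank $c$, by $\sO_Y\cdot\lambda$. Hence $I^j/I^{j+1}$ is a successive extension of $\binom{j+c}{c}$ copies of $\sO_Y$. The length of $H^0(Y_n,\sL^\delta)$ is therefore at most $\binom{n+c}{c+1}h^0(Y,\sL^\delta)$. Finally $h^0(Y,\sL^\delta)\leq C\delta^g$, and $k$ is finite.
\end{proof}

Each point of $Y$ has an affine neighbourhood $U\subset\sB$ with \'etale coordinates $x_1,\dots,x_g,z_1,\dots,z_c$ such that $I=(\lambda,z_1,\dots,z_c)$ on $U$. The $I$-adic completion of $\sO(U)$ is then $R=R^0[[z]]$, where $R^0$ is the $\lambda$-adic completion of $\sO(U)/(z)$. Analytic functions on $]Y\cap U[$ are the series
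$$\varphi=\sum_{m} a_mz^m,\qquad a_m\in R^0[1/p],$$
which converge for $|z|<1$. Writing $\ord$ for the $\lambda$-adic order, we put
$$w(\varphi)=\min_m\,(\ord a_m+|m|).$$
Then $|\lambda|^{w(\varphi)}$ is the supremum of $|\varphi|$ on the closed tube $|z|\leq|\lambda|$, so $w$ does not depend on the coordinates. An element $\varphi$ of $R$ lies in $I^nR$ if and only if $w(\varphi)\geq n$. We thus have a ring homomorphism
\begin{equation}\label{red}
R+\{w\geq n\}\ \longrightarrow\ R/I^nR=\sO(Y_n\cap U)
\end{equation}
with kernel $\{w\geq n\}$, compatible with shrinking $U$.

Say that $\varphi$ has \emph{logarithmic growth} if $\ord a_m\geq -C\log(2+|m|)$ for all $m$. Such functions form a ring containing $R[1/p]$. If all the $\partial\varphi/\partial z_j$ lie in $R[1/p]$, then the $m_ja_m$ are bounded, so $\varphi$ has logarithmic growth.

\begin{lemma}\label{growth}
Let $\varphi$ have logarithmic growth. There is $C$ such that $\lambda^a\varphi\in R+\{w\geq n\}$ whenever $n\geq2$ and $a\geq C\log n$.
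\end{lemma}

\begin{proof}
The coefficients with $|m|<2n$ have order at least $-C\log n$. For $|m|\geq 2n$, one has $\ord a_m+|m|\geq |m|/2-C\geq n-C$.
\end{proof}

\subsection{The zero estimate.} Choose a finite affine cover $(U_i)$ of $\sB$. Represent $\eta$ by closed $1$-forms $\eta_i$ on the generic fibres $U_{i,K}$ and a cocycle $(c_{ij})$ with $\eta_i-\eta_j=dc_{ij}$. Gluing the schemes $U_{i,K}\times\mathbb{A}^1$ by $t_i-t_j=c_{ij}$, we obtain a $\Ga$-torsor $E\to B$ with a closed $1$-form $\theta=dt_i-\eta_i$.

We may assume that $U_0$ contains the zero section. Then $E$ is a commutative algebraic group, an extension of $B$ by $\Ga$, whose origin is the point $t_0=0$ above $0$ \cite[Ch.~VII]{S59}. The form $\theta$ is invariant. Indeed, its difference with an invariant form which restricts to $dt$ on $\Ga$ descends to a regular form on $B$. Let $W\subset\Lie E$ be the kernel of $\theta$; it has dimension $N$.

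\begin{lemma}\label{zero}
Assume that $\eta$ vanishes on no non-zero abelian subvariety of $B_{\Qb}$, and fix an embedding $E\subset\P^r$. A form of degree $\delta\geq1$ which is not identically zero on $E$ vanishes at the origin, along $W$, to order at most $C\delta^{1+1/N}$.
\end{lemma}

\begin{proof}
We use the one-point case of Philippon's zero estimate \cite[Th.~2.1]{Ph}. It states that if the order exceeds $(N+1)T$, then there is a connected algebraic subgroup $E'\neq E$ with
$$\binom{T+s}{s}\,\delta^{\dim E'}\leq C\,\delta^{N+1},\qquad s=\dim W/(W\cap\Lie E').$$
If $E'=0$, this gives $T^N\leq C\delta^{N+1}$.

Suppose $E'\neq0$. If $\Lie E'$ were contained in $W$, then $E'\cap\Ga$ would be trivial. So $E'$ would be a section of the torsor over a non-zero abelian subvariety $B'$, with $\theta|_{E'}=0$. This would mean that $\eta$ vanishes on $B'$. Hence $W+\Lie E'=\Lie E$. Then $s=N+1-\dim E'\geq1$, and $T\leq C\delta$.
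\end{proof}

\subsection{Proof of Theorem \ref{trans}.} \

\smallskip
$a)$ ({\it Reduction}). If $\eta$ vanishes on two abelian subvarieties of $B_{\Qb}$, it vanishes on their sum. So there is a largest one, $B'$, and it is defined over $K$. The class $\eta$ comes from a class on $B/B'$ which satisfies the assumption of Lemma \ref{zero}. That class vanishes on the image of $Y$, because a surjection of abelian varieties induces an injection on $H^1_{rig}$. We must show that this image is zero.

We may therefore assume that $\eta$ is as in Lemma \ref{zero} and that $g\geq1$, and look for a contradiction.

\smallskip
$b)$ ({\it The analytic section}). Since $E\to B$ is affine, the pull-back of an ample bundle is ample. So we can choose $\sL$ and an embedding $E\subset\P^r$ given by sections $X_0,\dots,X_r$ of the pull-back of $\sL$. We refine the cover so that $\sL$ is trivial on each $U_i$, and so that each $U_i$ meeting $Y$ has coordinates as above. Over $U_{i,K}$, each $X_j$ is a polynomial in $t_i$ with coefficients in $\sO(U_{i,K})$.

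As $\eta$ vanishes on $Y$, there are analytic functions $h_i$ on $]Y\cap U_i[$ with
$$dh_i=\eta_i,\qquad h_i-h_j=c_{ij}.$$
Subtracting a constant, we may assume $h_0(0)=0$. The equations $t_i=h_i$ define a section of $E$ over $]Y[$ on which $\theta$ vanishes. Its germ at the origin is $\exp W$.

Let $\xi_j\in H^0(]Y[,\sL)$ be the pull-back of $X_j$ by this section. The $h_i$ have logarithmic growth, hence so do the local expressions of the $\xi_j$. Let $n\geq2$. By Lemma \ref{growth} and \eqref{red}, there is an integer $a\leq C\log n$ such that each $\lambda^a\xi_j$ defines a section $\sigma_j\in H^0(Y_n,\sL)$.

\smallskip
$c)$ ({\it The auxiliary polynomial}). Let $\delta$ be large, and put
$$T=\delta^{1+1/N},\qquad n=\lceil T(\log\delta)^2\rceil.$$
Since $\dim E=N+1$, we can choose at least $C^{-1}\delta^{N+1}=C^{-1}T^N$ monomials of degree $\delta$ which are linearly independent on $E$. They have at least $\exp(C^{-1}T^{N+1})$ linear combinations with integer coefficients in $[0,e^T]$. On the other hand, Lemma \ref{count} gives
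$$\log\#H^0(Y_n,\sL^\delta)\ \leq\ C\,T^{N+1}\,\delta^{-g/N}(\log\delta)^{2N+2}.$$
This is $o(T^{N+1})$, because $g\geq1$. By the box principle, there is a form $P$ of degree $\delta$, not identically zero on $E$, with integer coefficients of absolute value at most $e^T$, such that $P(\sigma_0,\dots,\sigma_r)=0$.

Let $f$ be the function $P(\xi_0,\dots,\xi_r)$ on $]Y\cap U_0[$. Then $\lambda^{a\delta}f$ lies in the kernel of \eqref{red}, that is,
$$w(f)\geq n-a\delta.$$

\smallskip
$d)$ ({\it Conclusion}). Let $y_1,\dots,y_N$ be \'etale coordinates on $U_0$ which vanish on the zero section. By Lemma \ref{zero}, some derivative $\gamma=\partial_y^\alpha f(0)$ with $|\alpha|\leq CT$ is non-zero. The polydisc $|y|\leq|\lambda|$ around $0$ is contained in the closed tube. So Cauchy's inequality gives
\begin{equation}\label{small}
\ord\gamma\ \geq\ n-a\delta-CT.
\end{equation}

The $K$-algebra $\sO(U_{0,K})[h_0]$ is finitely generated and stable under the $\partial/\partial y_j$. Its elements take values in $K$ at $0$, so $\gamma\in K$. Fix generators which include the $\xi_j$. Applied to a polynomial of degree $d\geq1$ in these generators, one derivation raises the degree by at most $C$. It multiplies the denominator by a fixed integer, and multiplies the sum of the absolute values of the coefficients, at any archimedean place, by at most $Cd$. Consequently $\gamma$ has a denominator at most $\exp(CT\log T)$, and its conjugates obey the same bound. By the product formula,
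$$\ord\gamma\leq CT\log T.$$
With \eqref{small}, this yields $n\leq CT\log\delta$, which is false for large $\delta$. \qed

\section{Density of Frobenius}

\subsection{Frobenius tori.} Let $A/K$ be an abelian variety with good reduction at $v$. Fix any embedding $\iota$ inducing $v$, and use it to regard $\Qb$ as a subfield of $\Qb_p$. Put $V=H^1_{dR}(A_{\Qb})$.

The Frobenius endomorphism $\pi$ of the reduction $A_k$ induces a semisimple automorphism $\Phi$ of $V\otimes\Qb_p$, with algebraic eigenvalues. A finite extension of $K$ replaces $\Phi$ by a power. On a Tate twist $(j)$, the action of $\Phi$ is multiplied by $(\#k)^{-j}$.

By Deligne \cite{D}, the de Rham components of the Hodge classes on the powers of $A$ are defined over $\Qb$. They cut out a connected reductive $\Qb$-group $G\subset GL(V)$, which becomes the Mumford--Tate group over $\C$. It commutes with the endomorphisms of the $A^n$. Its invariants in $H^{2j}_{dR}(A^n_{\Qb})(j)$ are the $\Qb$-linear combinations of Hodge classes.

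By a theorem of Blasius and Wintenberger \cite{Bl}, $\varpi_\iota$ sends the de Rham component of a Hodge class to its Betti component. Thus Hodge classes belong to $\sG^\ast_\iota(A^n)$.

\begin{lemma}\label{fixed}
Every $\xi\in\sG^\ast_\iota(A^n)$ is fixed by a positive power of $\Phi$.
\end{lemma}

\begin{proof}
We may assume that $\xi$ is defined over $K$. The isomorphism $\varpi_\iota$ is equivariant for $Gal(\Qb_p/K_v)$, so the \'etale class $b=\varpi_\iota(\xi)$ is invariant under this group. Moreover $\varpi_\iota$ comes from a Frobenius-equivariant isomorphism over $B_{cris}$ \cite{F89}, and $b\otimes1$ is fixed by the Frobenius of $B_{cris}$.
\end{proof}

In particular, a positive power of $\Phi$ lies in $G(\Qb_p)$. The identity component $T_v$ of the Zariski closure of $\Phi^\Z$ is therefore a subtorus of $G_{\Qb_p}$, the \emph{Frobenius torus}. Its dimension is the rank of the group generated by the eigenvalues of $\pi$.

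\begin{defn}
The place $v$ has \emph{maximal rank} if $\dim T_v$ is the rank of $G$.
\end{defn}

\begin{rems}\label{exist}
$i)$ The condition is insensitive to finite extensions of $K$. It holds whenever $\dim T_v=\dim A+1$, which can be checked on the Weil polynomial at $v$.

\smallskip
$ii)$ Let $H_\ell$ be the Zariski closure of the image of $Gal(\Qb/K)$ on $H^1(A_{\Qb},\Q_\ell)$. It is connected after a finite extension of $K$. By a theorem of Serre, the places with $\dim T_v=\operatorname{rank}H_\ell$ then have density one \cite[Th.~1.2]{LP}. If the Mumford--Tate conjecture holds for $A$, these are the places of maximal rank.
\end{rems}

\subsection{The main theorem.} The next statement holds at every place of good reduction.

\begin{prop}\label{kernel}
For any $Q\in\Qb[t]$, the $\Qb$-space $\{\eta\in V : Q(\Phi)\eta=0\}$ is stable under $G$.
\end{prop}

\begin{proof}
Write $Q=\sum_{j=0}^r a_jt^j$ and $B=A^{r+1}$. Let $Y\cong A_k$ be the image of $(1,\pi,\dots,\pi^r)$ in the reduction of $B$. For $\eta\in V$, put
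$$\eta_B=\sum_j a_j\,pr_j^\ast\eta\ \in H^1_{dR}(B_{\Qb}).$$
The restriction of $\eta_B$ to $Y$ is $Q(\Phi)\eta$.

Suppose it is zero. We apply Theorem \ref{trans} over a number field of definition of $\eta_B$. We obtain an abelian subvariety $B'$ on which $\eta_B$ vanishes and whose reduction contains $Y$. Since $B'$ is the image of an endomorphism of $B_{\Qb}$, the classes which vanish on $B'$ form a $G$-stable subspace. Hence for $u\in G(\Qb)$ the class $u\eta_B=(u\eta)_B$ vanishes on $B'$, and so on $Y$. This says that $Q(\Phi)u\eta=0$.
\end{proof}

\begin{cor}\label{spec}
Let $U\subset V$ be an irreducible representation of $G$. Let $U'\subset U$ be a non-zero $\Qb$-subspace such that $U'\otimes\Qb_p$ is stable under $T_v$. Then every weight of $T_v$ in $U$ occurs in $U'$.
\end{cor}

\begin{proof}
Enlarging $K$, we may assume that $\Phi$ generates a dense subgroup of $T_v$. A character of $T_v$ is then determined by its value at $\Phi$. The minimal polynomial $Q$ of $\Phi$ on $U'\otimes\Qb_p$ has algebraic coefficients. By Proposition \ref{kernel}, $Q(\Phi)$ kills the representation of $G$ generated by $U'$, which is $U$.
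\end{proof}

\begin{thm}\label{main}
Assume that $v$ has maximal rank. Let $M\subset G$ be a closed subgroup defined over $\Qb$. If $M(\Qb_p)$ contains a positive power of $\Phi$, then $M=G$.
\end{thm}

\begin{proof}
We may assume that $M$ is connected. Over $\Qb_p$ it contains $T_v$, which is a maximal torus of $G$. Let $\Delta$ be the set of roots of $G$ with respect to $T_v$. Let $\Delta_M$ be the set of $\alpha\in\Delta$ such that $\Lie M$ contains both root spaces $\mathfrak g_\alpha$ and $\mathfrak g_{-\alpha}$. The roots of the reductive quotient of $M$ belong to $\Delta_M$.

\smallskip
$a)$ ({\it $\Delta_M$ generates the root lattice}). Let $\alpha\in\Delta$. Since $V$ is faithful, $\mathfrak g_\alpha$ acts non-trivially on some irreducible $G$-representation $U\subset V$. So $\alpha$ is the difference of two weights of $U$. Choose an irreducible $M$-subrepresentation $U'\subset U$ over $\Qb$. By Corollary \ref{spec}, both weights occur in $U'$.

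Now $U'$ remains irreducible over $\Qb_p$, and the unipotent radical of $M$ acts trivially on it. Its weights are therefore congruent modulo the roots of the reductive quotient. Thus
$$\alpha=\beta_1+\dots+\beta_m,\qquad \beta_i\in\Delta_M.$$

$b)$ ({\it The argument of Borel and de Siebenthal} \cite{BS}). We show by induction on $m$ that a root of this form lies in $\Delta_M$. Take a Weyl-invariant scalar product. As $(\alpha,\alpha)>0$, we have $(\alpha,\beta_i)>0$ for some $i$. So either $\alpha=\beta_i$, or $\alpha-\beta_i$ is a root. In the second case $\alpha-\beta_i\in\Delta_M$ by induction, and
$$\mathfrak g_{\pm\alpha}=[\mathfrak g_{\pm(\alpha-\beta_i)},\mathfrak g_{\pm\beta_i}]\subset\Lie M.$$
Hence $\Delta_M=\Delta$, and $M=G$.
\end{proof}

\begin{rem}
Some hypothesis on $v$ is needed: at a supersingular place, a power of $\Phi$ is a homothety. Note also that $M$ is not assumed to be observable, so the theorem says more than a statement about invariants. For instance, if $G$ is not a torus, none of the Borel subgroups containing $T_v$ is defined over $\Qb$.
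\end{rem}

\subsection{The conjecture of Ogus at one place.}

\begin{cor}\label{ogus}
Assume that $v$ has maximal rank. If $\xi\in H^{2j}_{dR}(A^n_{\Qb})(j)$ is fixed by a positive power of $\Phi$, then $\xi$ is a $\Qb$-linear combination of Hodge classes.
\end{cor}

\begin{proof}
Apply Theorem \ref{main} to the stabilizer of $\xi$ in $G$.
\end{proof}

Ancona and Fr\u{a}\c{t}il\u{a} \cite[\S 3]{AF} ask whether an algebraic class in characteristic $p$ lifts as soon as it is rational in de Rham cohomology. At our places this reduces to the Hodge conjecture.

\begin{cor}
Assume that $v$ has maximal rank and that the Hodge conjecture holds for $A^n$. If the class $\xi$ of a $\Q$-cycle on $A^n_{\bar k}$ lies in $H^\ast_{dR}(A^n_{\Qb})$, then it is the class of a $\Q$-cycle on $A^n_{\Qb}$.
\end{cor}

\begin{proof}
By Corollary \ref{ogus}, $\xi=\sum c_i\xi_i$, where the $\xi_i$ form a basis of the Hodge classes. The intersection pairing is perfect on Hodge classes. Hence each $c_i$ is the intersection number of $\xi$ with the reduction of a $\Q$-cycle, and is rational.
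\end{proof}

In degree $2$, the Mumford--Tate conjecture is not needed to produce suitable places.

\begin{prop}\label{div}
For $j=1$, the conclusion of Corollary \ref{ogus} holds at every place of good reduction with $\dim T_v=\operatorname{rank}H_\ell$.
\end{prop}

\begin{proof}
The rank of $H_\ell$ does not depend on $\ell$ (Serre), so we take $\ell\neq p$. Let $U_1,\dots,U_s$ represent the isomorphism classes of irreducible $G$-subrepresentations of $V$. By Faltings \cite{F83}, $H^0_\ell$ is reductive and has the same commutant as the Mumford--Tate group. So its irreducible constituents over $\Qb_\ell$ have the dimensions $\dim U_1,\dots,\dim U_s$.

These constituents are minuscule \cite[Cor.~5.11]{P}. The weights of each one form a single Weyl orbit and have multiplicity one, and distinct constituents have distinct orbits. By assumption, a power of the $\ell$-adic Frobenius generates a maximal torus of $H^0_\ell$. After enlarging $K$, we find that $\pi$ has $\sum\dim U_i$ distinct eigenvalues, and that $\Phi\in T_v$. Thus the weights of $T_v$ on $\bigoplus U_i$ have multiplicity one.

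Let $M\subset G$ be the stabilizer of $\xi$. By Corollary \ref{spec}, the $U_i$ are irreducible under $M$. They are pairwise non-isomorphic, as their weights differ. So $M$ and $G$ have the same invariants in $\End(V^n)$. A polarization embeds $H^2_{dR}(A^n_{\Qb})(1)$ equivariantly in $\End(V^n)$, so $G$ fixes $\xi$.
\end{proof}

\section{Fontaine's question}

\subsection{The weak form.}

\begin{thm}\label{weak}
Let $A/K$ be an abelian variety with good reduction at $v$, and let $\iota$ be any embedding inducing $v$.

\smallskip
$1)$ If $v$ has maximal rank, then $\sG^\ast_\iota(A^n)$ is the space of Hodge classes on $A^n$, for all $n$.

\smallskip
$2)$ If $\dim T_v=\operatorname{rank}H_\ell$, then the classes of degree $2$ in $\sG^\ast_\iota(A^n)$ are the classes of $\Q$-divisors, for all $n$.
\end{thm}

\begin{proof}
We have seen that Hodge classes lie in $\sG^\ast_\iota(A^n)$. Conversely, let $\xi\in\sG^\ast_\iota(A^n)$, of degree $2$ in case $2)$. Take a $\Q$-basis of the Hodge classes, with de Rham components $\xi_i$ and Betti components $b_i$. By Lemma \ref{fixed}, together with Corollary \ref{ogus} or Proposition \ref{div}, we have $\xi=\sum c_i\xi_i$ with $c_i\in\Qb$. Then $\varpi_\iota(\xi)=\sum c_ib_i$. This class is rational, so $c_i\in\Q$. In case $2)$, we conclude by the Lefschetz theorem on $(1,1)$-classes.
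\end{proof}

The Tate conjecture for the powers of $A$, over the finite extensions of $K$, implies the Mumford--Tate conjecture for $A$ and the Hodge conjecture for its powers. In view of Remark \ref{exist}, we obtain the following complement to Andr\'e's theorem.

\begin{cor}
Assume this Tate conjecture, and assume that $H_\ell$ is connected. There is a set of places of $K$ of density one such that the weak form of Question \ref{Q} holds for all $A^n$ and for all embeddings above these places. In degree $2$, this is true without the Tate conjecture.
\end{cor}

\begin{exs}
$i)$ Suppose that $H_\ell$ is the group of symplectic similitudes. By Serre, this is the case when $\dim A$ is odd and $\End A_{\Qb}=\Z$ (see \cite{P}). The Tate classes on the $A^n$ are then generated by divisors, so the corollary is unconditional.

\smallskip
$ii)$ Since $\varpi_\iota$ respects motivated correspondences, Theorem \ref{weak} $1)$ extends to any $X$ whose motive, in the sense of \cite{A96}, lies in the tensor category generated by $A$. This applies to a K3 surface and its Kuga--Satake variety, for which the Mumford--Tate conjecture is known \cite{A96b}. So the weak form holds for any K3 surface, for all embeddings above a set of places of density one, after a finite extension of $K$.
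\end{exs}

\subsection{The strong form for elliptic curves.} In Andr\'e's example the reduction is multiplicative. At an ordinary place, the dependence on $\iota$ disappears.

\begin{thm}\label{strong}
Let $A/K$ be an elliptic curve with good ordinary reduction at $v$. For every $\iota$ inducing $v$, the $\iota$-periods of $A$ have transcendence degree $\dim G$ over $\Q$. This is $2$ if $A$ has complex multiplication, and $4$ otherwise.
\end{thm}

\begin{proof}
Let $\Omega\in GL_2(B_{dR})$ be the matrix of $\varpi_\iota$ on $H^1$. Let $\rho$ be the representation of $Gal(\Qb_p/K_v)$ on $H^1_B(A)\otimes\Q_p$, and $L$ the Zariski closure of its image. We have $\sigma(\Omega)=\rho(\sigma)^{-1}\Omega$. Hence a polynomial over $\Q$ which vanishes at $\Omega$ vanishes on $L(B_{dR})\,\Omega$.

By Serre--Tate theory \cite[Ch.~IV, A.2.4]{S68}, $L$ has dimension $2$ if $A$ has complex multiplication, and is a Borel subgroup otherwise. In the first case the transcendence degree is at least $2$. It is at most $2$ because $\varpi_\iota$ commutes with the endomorphisms of $A$.

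In the second case $G=GL_2$. The two Frobenius eigenvalues of an ordinary curve are multiplicatively independent, so $v$ has maximal rank. Let $e^\ast$ be a linear form on $H^1_B(A)\otimes\Q_p$ whose kernel is the $L$-stable line. This line corresponds under $\varpi_\iota$ to a $\Phi$-stable line $K_v\eta\subset H^1_{dR}(A)\otimes K_v$. The set $L(B_{dR})\,\Omega$ consists of the invertible matrices $Z$ with
$$e^\ast(Z\eta)=0.$$
It is dense in this hyperplane.

Suppose that a non-zero polynomial over $\Q$ vanishes at $\Omega$. It is then divisible by the linear form $e^\ast\otimes\eta$, which must be proportional to a form with coefficients in $\Qb$. Therefore the line spanned by $\eta$ is defined over $\Qb$. Its stabilizer is a proper $\Qb$-subgroup of $G$ containing $\Phi$, contrary to Theorem \ref{main}.
\end{proof}

\end{document}
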